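# Asymmetric and spatially chaotic irrotational gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical steady water wave problem (two-dimensional, irrotational, finite depth, no surface tension) has periodic solutions with no axis of symmetry. More generally, every bi-infinite sequence of three symbols occurs as the pattern of crest heights of a steady wave. The proof rests on a global description of solitary waves: there is exactly one for each crest speed, they form a single analytic curve, and the Froude number has infinitely many turning points along it.

## 1. Introduction

Choose units in which gravity and the volume flux equal 1. A steady irrotational gravity wave over a flat bed consists of a surface $\eta>0$, a stream function $\Psi$ and a constant $R$ such that

$$
\begin{aligned}
&\Delta\Psi=0 &&\text{in } 0<y<\eta(x),\\
&\Psi=0 &&\text{on } y=0,\\
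&\Psi=1,\quad \tfrac12|\nabla\Psi|^2+y=R &&\text{on } y=\eta(x).
\end{aligned}\tag{1}
$$

The flow force $S=\int_0^{\eta}(R-y+\frac12\Psi_y^2-\frac12\Psi_x^2)\,dy$ is independent of $x$. The uniform stream of speed $c$ has depth $1/c$, Froude number $c^{3/2}$, and

$$R_c=\frac{c^2}{2}+\frac1c,\qquad S_c=c+\frac1{2c^2}.$$

A wave is *asymmetric* if no translate of $\eta$ is even.

### Previous results

In 1987 Zufiria found asymmetric periodic gravity waves, first in a finite-depth model and then numerically for the full problem in deep water [17]. Proving that such waves exist is a long-standing problem; see [16] for its history. The rigorous results so far concern other equations.

- Mæhlen and Svensson Seth [12] constructed small asymmetric periodic waves for the capillary-gravity Whitham equation. Svensson Seth [14] extended the method to a class of equations.
- With surface tension, Buffoni, Groves and Toland [3] found many multi-pulse solitary waves of the Euler equations.
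- With vorticity, Kozlov and Lokharu [9] found asymmetric waves that are not known to be periodic. Wang, Yan and Zhou [16] recently constructed asymmetric periodic waves carrying three concentrated vortices.

These constructions need surface tension or vorticity. To our knowledge, no asymmetric solution of (1) has been proved to exist.

For solitary waves, Amick and Toland [1] constructed a connected set of solutions reaching the highest wave. Plotnikov [13] proved that the Froude number does not always determine the wave; see also Kozlov [8]. These arguments do not distinguish turning points from secondary bifurcations, and they do not exclude other branches. The formal asymptotics of Longuet-Higgins and Fox [11] predict infinitely many turning points.

### New results

**Theorem 1.** There is a nonempty open set $\mathcal O\subset(1,\infty)$ with the following property. For each $c\in\mathcal O$ there are distinct numbers $H_1,H_2,H_3$ and constants $C,\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$ and every sequence $(a_j)\in\{1,2,3\}^{\mathbb Z}$, problem (1) has a smooth solution satisfying:

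1. $R=R_c$, $S=S_c+\varepsilon$, and $\inf\Psi_y>0$.
2. The local maxima of $\eta$ form a bi-infinite increasing sequence $(x_j)$, and $|\eta(x_j)-H_{a_j}|\le C\varepsilon$ for all $j$.
3. If $(a_j)$ has period $n$, then the wave is periodic, with period $x_n-x_0$.

**Corollary.** For every $n\ge3$, problem (1) has asymmetric periodic solutions with exactly $n$ crests per minimal period. It also has uncountably many solutions, distinct modulo translation and with the same $R$ and $S$, that are neither periodic nor solitary.

*Proof.* For small $\varepsilon$, the profile determines $(a_j)$ up to a shift, and reflecting the profile reverses the sequence. The periodic repetition of the $n$-letter word $1\,2\,3\cdots3$ has minimal period $n$. It contains $12$ but not $21$, so the wave is asymmetric. Non-periodic sequences give the second claim. ∎

The *crest speed* of a solitary wave is the value of $|\nabla\Psi|$ at its crest.

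**Theorem 2.**

1. For each $p\in(0,1)$ there is, up to translation, exactly one solitary wave with crest speed $p$. There is none with $p\ge1$.
2. This wave and its speed at infinity $c(p)$ depend analytically on $p$. Moreover $c(p)\to1$ as $p\to1$, and $c(p)$ has a limit $c_*$ as $p\to0$.
3. The kernel of the linearised problem at fixed $R$ is spanned by the translation mode if and only if $dc/dp\ne0$.
4. The derivative $dc/dp$ changes sign infinitely often as $p\to0$.

The main new tool is a monotonicity formula comparing two solitary waves (Section 3). Theorem 2 yields three nondegenerate solitary waves with the same speed, and we prove Theorem 1 by gluing them in any order.

The set $\mathcal O$ accumulates at $c_*$. The waves of Theorem 1 have large amplitude and widely spaced crests. We do not treat infinite depth.

Three ideas are borrowed.

- The transformation in Lemma 7 and the growth of the Morse index are due to Plotnikov [13]; see also [2].
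- The relation between a small eigenvalue and the direction of a branch follows Crandall and Rabinowitz [5].
- The gluing is modelled on "homoclinic bellows" in finite-dimensional Hamiltonian systems [15, 7].

We prove the versions that we need.

## 2. Conformal formulation

Let $\Sigma=\{\zeta=s+it:0<t<1\}$. Let $X$ be the real Banach algebra of functions in $C_b^{1,1/2}(\overline\Sigma)$ that are holomorphic in $\Sigma$ and real on the bed $t=0$. Let $Y=C_b^{1,1/2}(\mathbb R)$.

We call $h$ *even* if $h(-\bar\zeta)=\overline{h(\zeta)}$, and *odd* if $h(-\bar\zeta)=-\overline{h(\zeta)}$. Even functions are real on $s=0$. The even subspaces are denoted $X_e$ and $Y_e$.

Throughout we write
$$f=\tau+i\theta,\qquad q=e^\tau,\qquad h=\sigma+iu.$$
Unless the interior is indicated, these real functions are evaluated on the surface $t=1$ and regarded as functions of $s$.

Define the vertical mean $Mh(s)=\int_0^1\operatorname{Re}h(s+it)\,dt$. The Cauchy–Riemann equations give

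$$(Mh)'(s)=\operatorname{Im}h(s+i).\tag{2}$$

In particular, $M$ gains one derivative.

By reflection in the bed and Schauder estimates, the trace map $h\mapsto\sigma$ is an isomorphism $X\to Y$. The same holds in higher Hölder spaces. Poisson's formula gives

$$Mh=K*\sigma,\qquad K(s)=\frac1\pi\log\coth\frac{\pi|s|}{4},\qquad \widehat K(k)=\frac{\tanh k}{k}.$$

The kernel $K$ is positive, decreases in $|s|$, and has integral 1. If $g$ is holomorphic, real on the bed, and $g'\in X$, then $\psi=\operatorname{Im}g$ equals $Mg'$ on the surface. Hence

$$\psi=K*\psi_t\quad\text{on } t=1.\tag{3}$$

We study the equation

$$\mathcal B(f):=\tfrac12q^2+Me^{-f}=R.\tag{4}$$

The map $\mathcal B:X\to Y$ is real-analytic. Since $M$ gains a derivative, solutions of (4) are smooth, with all derivatives bounded.

Suppose $f$ solves (4) and $\sup|\theta|<\pi/2$. Then $z(\zeta)=\int_0^\zeta e^{-f}$ satisfies $\inf\operatorname{Re}z'>0$, so it maps $\Sigma$ conformally onto the region under a graph. The function $\Psi(z)=\operatorname{Im}\zeta$ solves (1), with $\Psi_y+i\Psi_x=e^f$. The height of the surface is $y=Me^{-f}$. By (2) and (4),

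$$y'=-\frac{\sin\theta}{q},\qquad q^2q'=\sin\theta.\tag{5}$$

For an even solution, (3) with $g=f$ gives Nekrasov's equation. With $W=q^{-3}\sin\theta/\theta$, it reads

$$\theta(s)=K*(W\theta)(s)=\int_0^\infty\big[K(r-s)-K(r+s)\big]W(r)\theta(r)\,dr.\tag{6}$$

The kernel in brackets is positive for $r,s>0$.

A **solitary wave** is an even solution $f\in X$ of (4) such that $0<\theta(s)<\pi/2$ for $s>0$, and $f\to\log c$ uniformly as $|s|\to\infty$ for some $c>1$. Its crest speed is $p=q(0)$, and $R=R_c$. We use two published results.

- **Existence** (Amick–Toland [1]). A solitary wave exists for every $p\in(0,1)$. In our units their parameter is $6/(\pi p^3)$, and it takes every value greater than $6/\pi$.
- **Qualitative theory** (Craig–Sternberg [4], Kozlov–Lokharu–Wheeler [10]). Every nontrivial smooth solution of (1) that tends to one uniform stream at both ends has $c>1$, is symmetric, and decreases strictly on each side of its crest.

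The second result serves only to show that our definition loses no generality.

## 3. A comparison inequality

For $c_1,c_2\ge1$ put
$$E(c_1,c_2)=\tfrac14(c_1-c_2)^2-\big(c_1^{-1/2}-c_2^{-1/2}\big)^2.$$
By the mean value theorem, $E>0$ unless $c_1=c_2$.

**Proposition 3.** Let each of $f_1,f_2$ be a solitary wave or a constant $\log c$ with $c\ge1$. Write $p_j=q_j(0)$ and $c_j=q_j(\infty)$. Then

$$\int_0^1\big(e^{-f_1(it)/2}-e^{-f_2(it)/2}\big)^2dt+E(c_1,c_2)\le\tfrac14(p_1-p_2)^2.\tag{7}$$

In particular, $p_1=p_2$ implies $f_1=f_2$.

*Proof.* Let $\Phi=(e^{-f_1/2}-e^{-f_2/2})^2\in X$, and take $s>0$. By (2), the concavity of the sine on $[0,\pi]$, and (5),

$$
\begin{aligned}
(M\Phi)'&=\frac{2\sin\frac{\theta_1+\theta_2}{2}}{\sqrt{q_1q_2}}-\frac{\sin\theta_1}{q_1}-\frac{\sin\theta_2}{q_2}\\
&\ge\sum_{j=1}^2\Big(\frac{q_j^2}{\sqrt{q_1q_2}}-q_j\Big)q_j'.
\end{aligned}
$$

With $r=\sqrt{q_1/q_2}$ we have

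$$\frac{q_1^2}{\sqrt{q_1q_2}}-q_1-\frac{q_1-q_2}{2}=\frac{q_2}{2}(r-1)^2(2r+1)\ge0.$$

The same holds with the indices exchanged. Since $q_j'\ge0$, it follows that

$$(M\Phi)'\ge\tfrac12(q_1-q_2)(q_1'-q_2').$$

Thus $M\Phi-\frac14(q_1-q_2)^2$ is nondecreasing on $[0,\infty)$. Comparing its values at $0$ and $\infty$ gives (7).

Both $f_j$ are real on $s=0$. If $p_1=p_2$, then (7) shows that they agree on this segment, and hence everywhere. ∎

This proves Theorem 2(1). Existence is [1], and uniqueness is Proposition 3. A solitary wave with $p\ge1$ would have to equal the constant $\log p$, which is impossible. We denote the wave with crest speed $p$ by $f_p$.

The limits in Theorem 2(2) also follow. Taking $f_2=0$ gives $E(c(p),1)\le\frac14(1-p)^2$, so $c(p)$ is bounded and tends to 1 as $p\to1$. By (7), any two limit points of $c(p)$ as $p\to0$ coincide.

*Remark.* The same proof applies to even, monotone waves with $c>1$ and a Stokes corner, meaning $p=0$ and $|e^{-f}|\le C|\zeta-i|^{-1/3}$ near the crest. Indeed, $M\Phi$ is still continuous at $s=0$, by dominated convergence. So there is at most one such highest solitary wave.

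## 4. Tails and linearisation

Fix a solitary wave $f$. Put $\lambda=c^{-3}\in(0,1)$, and define $\mu\in(0,\pi/2)$ by $\mu\cot\mu=\lambda$.

**Lemma 4.** Let $\phi,w\in L^\infty(\mathbb R)$ satisfy $\phi=K*(w\phi)$. Suppose $0<\gamma<\pi/2$ and $|w|\le\lambda'<\gamma\cot\gamma$ for $|s|\ge s_0$. Then
$$|\phi(s)|\le C\|\phi\|_\infty e^{-\gamma|s|},$$
where $C$ depends only on $\gamma,\lambda',s_0$ and $\|w\|_\infty$.

*Proof.* Write $\phi=K*(1_{|s|<s_0}w\phi)+T\phi$, where $T\phi=K*(1_{|s|\ge s_0}w\phi)$. We have $\int Ke^{\pm\gamma s}ds=\tan\gamma/\gamma$. So $T$ has norm at most $\lambda'\tan\gamma/\gamma<1$ on $L^\infty$, both without weight and with either weight $e^{\pm\gamma s}$. Summing the Neumann series gives the result. ∎

**Lemma 5.** We have $\theta'(0)>0$. There are $b>0$ and $\mu'>\mu$ such that

$$f(\zeta)=\log c-be^{-\mu\zeta}+O(e^{-\mu's})\qquad(s\ge0).\tag{8}$$

The expansion may be differentiated any number of times.

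*Proof.* Divide (6) by $s$ and let $s\downarrow0$. Fatou's lemma gives $\theta'(0)\ge-2\int_0^\infty K'W\theta>0$.

We have $\tau'=W\theta$ and $W\to\lambda$. By Lemma 4, both $\theta$ and $\tau-\log c$ are $O(e^{-\gamma|s|})$ for every $\gamma<\mu$. Therefore $N=(W-\lambda)\theta$ is $O(e^{-2\gamma|s|})$. Taking Fourier transforms in (6) and extending harmonically gives

$$\widehat\theta(k,t)=\frac{\sinh kt}{k\cosh k-\lambda\sinh k}\,\widehat N(k).$$

If $k\neq0$ is a zero of the denominator, then $-k^2$ is an eigenvalue of $-d^2/dt^2$ with boundary conditions $v(0)=0$, $v'(1)=\lambda v(1)$. This problem is self-adjoint and positive, so $k$ is imaginary. Hence the only poles of the multiplier in $|\operatorname{Im}k|<\pi$ are simple ones at $\pm i\mu$.

The multiplier is $O(1/|k|)$ at infinity in this strip, uniformly in $t$. For $|\operatorname{Im}k|\le3\mu/2$, the function $\widehat N$ is holomorphic, bounded, and square integrable on horizontal lines. Moving the inversion contour to $\operatorname{Im}k=3\mu/2$ gives

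$$\theta(s,t)=be^{-\mu s}\sin\mu t+O(e^{-3\mu s/2})$$

for some real $b$. All derivatives of the remainder are bounded for $s\ge0$, so by interpolation they are $O(e^{-\mu's})$ with $\mu'=5\mu/4$. The Cauchy–Riemann equations now give (8).

It remains to show that $b>0$. Choose $\gamma$ with $\mu<\gamma<\min(\mu',\pi/2)$, and put $\lambda'=\gamma\cot\gamma<\lambda$. Choose $s_0>0$ such that $W\ge\lambda'$ for $s\ge s_0$. By the maximum principle and Hopf's lemma, for small $\delta>0$ the harmonic function
$$v=\theta(s,t)-\delta e^{-\gamma s}\sin\gamma t$$
is nonnegative on $s=s_0$. It vanishes on the bed, and $v_t\ge\lambda'v$ on the surface for $s\ge s_0$.

Test $\Delta v=0$ with the negative part $v_-$ over $s>s_0$. This gives

$$\iint|\nabla v_-|^2\le\lambda'\int v_-(s,1)^2\,ds\le\lambda'\iint|\nabla v_-|^2.$$

Thus $v\ge0$. Since $\gamma<\mu'$, this forces $b>0$. ∎

The linearisation of (4) at $f$ is

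$$Lh=\mathcal B'(f)h=q^2\sigma-M(e^{-f}h).$$

It preserves parity, and $Lf'=0$. We call $f$ **nondegenerate** if the kernel of $L$ in $X$ is $\mathbb Rf'$.

At the uniform stream the linearisation is $L_ch=c^2(\sigma-\lambda K*\sigma)$. Since $\lambda<1$, this is an isomorphism $X\to Y$.

The operator
$$q^{-2}L-c^{-2}L_c:\ h\mapsto\lambda Mh-q^{-2}M(e^{-f}h)$$
maps the unit ball of $X$ to a bounded subset of $C_b^{2,1/2}$ that decays uniformly at infinity. It is therefore compact. Hence $L$ is Fredholm of index zero, both from $X$ to $Y$ and from $X_e$ to $Y_e$.

The next lemma is the linear version of Proposition 3.

**Lemma 6.** The map $(h,r)\mapsto(Lh-r,\ \sigma(0))$ is an isomorphism $X_e\times\mathbb R\to Y_e\times\mathbb R$.

*Proof.* The map has index zero, so it suffices to prove injectivity. Let $Lh=r$ and $\sigma(0)=0$.

Every locally uniform limit of translates of $h$ to infinity lies in $X$ and solves $L_c\tilde h=r$. Therefore $h\to\sigma_\infty:=r/(c^2-c^{-1})$ as $s\to\infty$.

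Differentiating $Lh=r$ gives
$$(q^2\sigma)'=\frac{u\cos\theta-\sigma\sin\theta}{q}.$$
Combining this with (2) and $(q^2)'=2\sin\theta/q$, we find

$$
\begin{aligned}
\big(M(e^{-f}h^2)\big)'&=\frac{2\sigma u\cos\theta+(u^2-\sigma^2)\sin\theta}{q}\\
&=2\sigma(q^2\sigma)'+\frac{\sin\theta}{q}(\sigma^2+u^2)\\
&=(q^2\sigma^2)'+\frac{\sin\theta}{q}(3\sigma^2+u^2).
\end{aligned}
$$

So $M(e^{-f}h^2)-q^2\sigma^2$ is nondecreasing on $[0,\infty)$. At $s=0$ it is nonnegative, because $f$ and $h$ are real there and $\sigma(0)=0$. At infinity it equals $(c^{-1}-c^2)\sigma_\infty^2\le0$.

It is therefore constant, which forces $\sigma=u=0$ for $s>0$. Hence $h=0$ and $r=0$. ∎

Next we pass to a self-adjoint form of $L$. Put

$$V=q^{-3}\cos\theta-\theta',\qquad A=D\coth D-V,\qquad D=-i\,d/ds.$$

Here $D\coth D$ is the Dirichlet–Neumann operator of the strip, and it is the inverse of convolution with $K$. The operator $A$ is self-adjoint in $L^2(\mathbb R)$ with domain $H^1$. Since $V\to\lambda$, its essential spectrum is $[1-\lambda,\infty)$.

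By Dirichlet's principle, $\langle A\phi,\phi\rangle$ is the minimum of

$$Q(U)=\iint_\Sigma|\nabla U|^2-\int_{\mathbb R}V\,U(s,1)^2\,ds$$

over all $U\in H^1(\Sigma)$ that vanish on the bed and equal $\phi$ on the surface.

For $h\in X$ define
$$g=-e^f\int_0^\zeta e^{-f}h,\qquad \psi_h=\operatorname{Im}g.$$
Equivalently, $h=f'g-g'$ and $g(0)=0$. Since $g$ grows at most linearly and $f'$ decays exponentially, $g'\in X$. Conversely, every $g$ with $g'\in X$ and $g(0)=0$ arises in this way. The map $h\mapsto\psi_h$ is injective and preserves parity.

Write $\psi=\psi_h$. On the surface,

$$\sigma=\tau'\operatorname{Re}g-\theta'\psi-\psi_t,\qquad -M(e^{-f}h)=\operatorname{Im}(e^{-f}g)=\frac{\psi\cos\theta-\sin\theta\operatorname{Re}g}{q}.$$

By (5), the terms containing $\operatorname{Re}g$ cancel in $Lh$. We obtain

$$Lh=-q^2(\psi_t-V\psi).\tag{9}$$

**Lemma 7.**

(a) The map $h\mapsto\psi_h$ is a bijection from $\ker L$ to $\ker A$.

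(b) If $A\phi=\omega\phi$ with $|\omega|<1-\lambda$, then $\phi$ decays exponentially, and

$$\int q^{-2}\phi\,Lh\,ds=-\omega\int\phi\,\psi_h\,ds\qquad\text{for all }h\in X.\tag{10}$$

(c) The odd part of $\ker L$ is $\mathbb Rf'$. Moreover $\int q^{-1}\sin\theta\,Lh\,ds=0$ for all $h\in X$.

*Proof.* (a) If $Lh=0$, then (3) and (9) give $\psi=K*(V\psi)$. By Lemma 4, $\psi$ decays exponentially, so $\psi\in\ker A$.

Conversely, any $\phi\in\ker A$ lies in every Sobolev space $H^k$. Choose $g$ with $g(0)=0$ such that $g'\in X$ has real part $V\phi$ on the surface. By (3), $\operatorname{Im}g=\phi$ there. By (9), $f'g-g'\in\ker L$.

(b) We have $\phi=K*((V+\omega)\phi)$. Since $K\in L^2$, the function $\phi$ is bounded, and Lemma 4 applies. By (3) and Fubini's theorem, $\int\phi\psi_t=\int(V+\omega)\phi\psi$. Now (10) follows from (9).

(c) The function $\psi_{f'}$ is a nonzero multiple of $\psi_0=\operatorname{Im}e^f$. So the trace $q\sin\theta$ of $\psi_0$ lies in $\ker A$, and (10) gives the integral identity.

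The function $\psi_0$ is harmonic, is positive on $(0,\infty)\times(0,1]$, and satisfies $\partial_t\psi_0=V\psi_0$ on the surface. For smooth $U$ with compact support in that set, integration by parts gives

$$Q(U)=\iint\psi_0^2\,|\nabla(U/\psi_0)|^2.$$

By density and Fatou's lemma, the inequality "$\ge$" holds for every $U\in H^1(\Sigma)$ that vanishes on the bed and for $s\le0$.

Let $h\in\ker L$ be odd, and take $U=1_{s>0}\psi_h$. Then $Q(U)=\frac12\langle A\psi_h,\psi_h\rangle=0$. So $\psi_h$ is a multiple of $\psi_0$, and $h\in\mathbb Rf'$. ∎

## 5. The curve of solitary waves

We now complete the proof of Theorem 2. A dot denotes $d/dp$.

### Step 1: analyticity

Fix $p_0\in(0,1)$. By Lemma 6 and the implicit function theorem, the system
$$\mathcal B(f)=R,\qquad \tau(0)=\log p$$
has an analytic curve of solutions $(f,R)\in X_e\times\mathbb R$ through $f_{p_0}$. We check that these are solitary waves for $p$ near $p_0$.

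Any limit of translates of $f$ to infinity solves (4) and is close to $\log c(p_0)$ in $X$. Since $L_{c(p_0)}$ is invertible, this limit is the constant $\log c$, where $c>1$ and $R_c=R$. Thus $f\to\log c$ at infinity.

By continuity, $\sup|\theta|<\pi/2$, and there are $s_0>0$ and $\lambda'<1$, independent of $p$, such that $0<W\le\lambda'$ on $[s_0,\infty)$. Closeness in $C^1$ and Lemma 5 give $\theta>0$ on $(0,s_0]$. Equation (6) then yields
$$\sup_{s>0}\theta_-\le\lambda'\sup_{s>0}\theta_-.$$
So $\theta\ge0$ for $s>0$, and (6) makes the inequality strict.

By uniqueness, $f=f_p$. Hence $f_p$ and $R$ are analytic in $p$. So is $c$, because $dR_c/dc=c-c^{-2}>0$. This proves part 2.

Since $c(p)>1$ and $c(p)\to1$ as $p\to1$, the function $c$ is not constant. The zeros of $\dot c$ are therefore isolated.

### Step 2: the kernel

Differentiating the system gives $L\dot f=\dot R$ and $\dot\tau(0)=1/p$. If $h\in\ker L$ is even, Lemma 6 applied to $h-p\sigma(0)\dot f$ shows that $h=p\sigma(0)\dot f$.

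Thus the even kernel is trivial when $\dot c\ne0$, and equals $\mathbb R\dot f$ when $\dot c=0$. Together with Lemma 7(c), this proves part 3.

### Step 3: the Morse index changes only at turning points

Let $\nu(p)$ be the number of negative eigenvalues of $A_p$ on even functions, counted with multiplicity. It is finite. The potential $V_p$ is continuous in $p$ with values in $L^\infty$. By Step 2 and Lemma 7(a), $\nu$ is locally constant where $\dot c\ne0$.

Suppose $\dot c(p_0)=0$. Then $0$ is a simple isolated eigenvalue of $A_{p_0}$ on even functions, with eigenfunction $\psi_{\dot f}$. It continues to an eigenvalue $\omega(p)$, with a normalised eigenfunction $\phi_p$ that is continuous in $L^2$. By Lemma 4, $\phi_p$ decays exponentially, uniformly for $p$ near $p_0$. Taking $h=\dot f_p$ in (10) gives

$$\dot R\int q^{-2}\phi_p\,ds=-\omega(p)\int\phi_p\,\psi_{\dot f_p}\,ds.$$

Both integrals are continuous in $p$, and the second is nonzero at $p_0$. The first is also nonzero at $p_0$. Otherwise (10) would give $\int q^{-2}\phi_{p_0}(Lh-r)\,ds=0$ for all $h$ and $r$, contradicting the surjectivity in Lemma 6.

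Near $p_0$, therefore, $\omega$ equals $\dot c$ times a nonvanishing continuous function. If $\dot c$ does not change sign at $p_0$, then $\nu$ has the same value on both sides of $p_0$.

### Step 4: the Morse index tends to infinity

Consider
$$G(\zeta)=(f(\zeta)-\log p)\tanh(\pi\zeta/2).$$
The pole at $\zeta=i$ cancels, so $G\in X$. This function is imaginary on $s=0$ and tends to $\log(c/p)$ as $s\to\infty$. By (2),

$$\log\frac cp=\int_0^\infty\theta\coth\frac{\pi s}{2}\,ds\ge\int_0^\infty\frac{2\theta}{\pi s}\,ds.$$

Since $\cos\theta\ge1-2\theta/\pi$ and $c$ is bounded,

$$\int_{p^3}^1\frac{\cos\theta}{s}\,ds\ge2\log\frac1p-\log c\longrightarrow\infty\qquad(p\to0).$$

Fix $k\in\mathbb N$. For small $p$ we can choose $k$ intervals $[\alpha,\beta]\subset[p^3,\frac12]$ such that
$$\int_\alpha^\beta\frac{\cos\theta}{s}\,ds=30$$
for each of them, and the enlarged intervals $(\alpha/2,2\beta)$ are disjoint. To do so, choose them from left to right. Each gap $[\beta,4\beta]$ uses at most $\log4$ of the integral.

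For each interval, let $\rho$ equal 1 on $[\alpha,\beta]$, vanish outside $(\alpha/2,2\beta)$, and be affine in $\log s$ on the two remaining pieces. The function $U=\rho(|\zeta-i|)$ is even in $s$ and vanishes on the bed. Its Dirichlet integral is $2\pi/\log2$.

By (5), $q^3\le p^3+3s\le4s$ on $[\alpha,\beta]$. Also
$$\int_0^\infty\theta'\rho^2\,ds=-\int_0^\infty\theta\,(\rho^2)'\,ds\le\frac\pi2.$$
Consequently

$$Q(U)\le\frac{2\pi}{\log2}+\pi-\frac12\int_\alpha^\beta\frac{\cos\theta}{s}\,ds<0.$$

The $k$ functions $U$ are nonzero on disjoint sets, so $Q$ is negative definite on their span. Hence $\nu(p)\ge k$, and $\nu(p)\to\infty$ as $p\to0$.

By Step 3, $\dot c$ changes sign in every interval $(0,p_1)$. This proves part 4 and completes the proof of Theorem 2. ∎

### Three waves with the same speed

Let $\mathcal O$ be the set of values that $c(\cdot)$ takes at three or more points where $\dot c\ne0$. This set is open.

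By Theorem 2(4), $c$ has strict local minima $p_0$ arbitrarily close to $0$. Every value slightly above $c(p_0)$ is taken once on each side of $p_0$. It is taken again further to the right, because $c(p)\to1<c(p_0)$ as $p\to1$. Only countably many values are critical. Hence $\mathcal O$ is nonempty and accumulates at $c_*$.

## 6. Proof of Theorem 1

Fix $c\in\mathcal O$ and put $R=R_c$. Let $f^{(1)},f^{(2)},f^{(3)}$ be distinct nondegenerate solitary waves with speed $c$. Their crest speeds $p_a$ are distinct, and so are their crest heights
$$H_a=R-\tfrac12p_a^2.$$
All constants and error terms below are uniform in the sequence $(a_j)$ and in its period.

Given centres $s_j$ with $s_0=0$ and gaps $\ell_j=s_{j+1}-s_j\ge\ell$, where $\ell$ is large, set

$$f^0=\log c+\sum_{j\in\mathbb Z}v_j,\qquad v_j(\zeta)=f^{(a_j)}(\zeta-s_j)-\log c.$$

By Lemma 5, $f^0$ is uniformly bounded in $X$.

### Step 1: the error

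We claim that

$$\|\mathcal B(f^0)-R\|_Y\le Ce^{-\mu\ell}.\tag{11}$$

Write $\mathcal B(\log c+v)=R+L_cv+\mathcal N(v)$. On an interval $I$, the function $\mathcal N(v)$ depends only on the restriction of $v$ to $I\times[0,1]$. As a map between the corresponding $C^{1,1/2}$ spaces, $\mathcal N$ is smooth and vanishes to second order at $0$.

Let $I$ have length one. Let $s_j$ be the centre nearest to its midpoint, at distance $d$, and let $d'$ be the distance to the next nearest centre. Then $2d'\ge d+d'\ge\ell$.

Put $w=\sum_{k\ne j}v_k$. Since $L_cv_k+\mathcal N(v_k)=0$ for every $k$,

$$\mathcal B(f^0)-R=\mathcal N(v_j+w)-\mathcal N(v_j)-\sum_{k\ne j}\mathcal N(v_k).$$

The norm of the right side on $I$ is at most $C(e^{-\mu(d+d')}+e^{-2\mu d'})$. This proves (11).

### Step 2: a uniform linear estimate

Fix a nonzero function $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$, and put $\chi_j=\chi(\cdot-s_j)$. For $h\in X$ and a bounded real sequence $\beta$, define

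$$T(h,\beta)=\Big(\mathcal B'(f^0)h-\sum_j\beta_j\chi_j,\ \big(\operatorname{Im}h(s_j+i)\big)_j\Big).$$

Sequences carry the supremum norm. We claim that, for large $\ell$,

$$\|h\|_X+\|\beta\|_\infty\le C\|T(h,\beta)\|.\tag{12}$$

The trace isomorphism, the bound $\|M(e^{-f^0}h)\|_Y\le C\|h\|_{C_b^{0,1/2}}$ and interpolation give

$$\|h\|_X\le C\big(\|\mathcal B'(f^0)h\|_Y+\|h\|_\infty\big).\tag{13}$$

Suppose (12) fails. Then there is a sequence of configurations with $\ell\to\infty$, and of pairs $(h,\beta)$ of norm one, such that $T(h,\beta)\to0$. By (13), $\|h\|_\infty+\|\beta\|_\infty$ stays bounded below. So there is a fixed $\delta>0$ and, for each term of the sequence, a point $r\in\mathbb R$ such that either

- $\max_t|h(r+it)|\ge\delta$, or
- $r=s_j$ and $|\beta_j|\ge\delta$ for some $j$.

After passing to a subsequence, one of two cases occurs.

*The distance from $r$ to the centres tends to infinity.* Translate $r$ to $0$ and take a locally uniform limit. This gives a nonzero $h\in X$ with $L_ch=0$, which is impossible.

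*The distance stays bounded.* Translate the nearest centre to $0$. In the limit we obtain one of the three solitary waves, with linearisation $L$, and a nonzero pair $(h,\beta)\in X\times\mathbb R$ such that
$$Lh=\beta\chi,\qquad \operatorname{Im}h(i)=0.$$
Lemma 7(c) gives $\beta\int q^{-1}\chi\sin\theta\,ds=0$, so $\beta=0$. By nondegeneracy, $h$ is a multiple of $f'$. But $\operatorname{Im}f'(i)=\theta'(0)>0$, so $h=0$.

Both cases lead to a contradiction, which proves (12).

### Step 3: solving up to multipliers

Assume now that $(a_j)$ and $(\ell_j)$ have period $n$. Restrict to $n$-periodic sequences and to functions of period $\ell_0+\dots+\ell_{n-1}$.

On these spaces $h\mapsto M(e^{-f^0}h)$ is compact, so $T$ is Fredholm of index zero. By (12) it has a uniformly bounded inverse. By (11) and the contraction principle, for large $\ell$ the system

$$\mathcal B(f^0+h)-R=\sum_j\beta_j\chi_j,\qquad \operatorname{Im}h(s_j+i)=0\quad(j\in\mathbb Z)\tag{14}$$

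has a unique periodic solution $(h,\beta)$ in a closed ball of fixed small radius. This solution satisfies

$$\|h\|_X+\|\beta\|_\infty\le Ce^{-\mu\ell}.\tag{15}$$

The solution depends continuously on the gaps, in the topology of locally uniform convergence. Indeed, if the gaps converge, every subsequential limit of the solutions has the limiting period, solves the limiting system, and lies in the same ball. It is therefore the unique solution.

### Step 4: removing the multipliers

For any $f\in X$, put $y=Me^{-f}$ and

$$S_f(s)=Ry-\tfrac12y^2+\tfrac12Me^f.$$

For a solution of (1) this is the flow force, by Cauchy's theorem applied to $e^{2f}dz=e^fd\zeta$. For general $f$, identity (2) gives

$$S_f'=(\mathcal B(f)-R)\,\frac{\sin\theta}{q}.\tag{16}$$

Take $f=f^0+h$ from Step 3. By (14) and (16), $S_f$ equals a constant $S_j$ on $[s_j+2,\,s_{j+1}+1]$. We will choose the gaps so that all the $S_j$ are equal.

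Let $b_j>0$ be the constant in (8) for $f^{(a_j)}$. Given a small $\varepsilon>0$, define

$$\kappa=c\Big(1-\frac{\sin2\mu}{2\mu}\Big)>0,\qquad \ell_j^*=\frac1\mu\log\frac{\kappa b_jb_{j+1}}{\varepsilon}.$$

Restrict the gaps to the cube $|\ell_j-\ell_j^*|\le1$. Then $e^{-\mu\ell_j}$ is comparable to $\varepsilon$, and (15) becomes $\|h\|_X\le C\varepsilon$.

We evaluate $S_j$ at the midpoint $m_j=s_j+\ell_j/2$. Put $v=f-\log c$. By (8) and the evenness of the solitary waves,

$$v(m_j+it)=\alpha e^{-i\mu t}+\tilde\alpha e^{i\mu t}+o(\sqrt\varepsilon),$$

where $\alpha=-b_je^{-\mu\ell_j/2}$ and $\tilde\alpha=-b_{j+1}e^{-\mu\ell_j/2}$.

Expand $S_f$ in powers of $v$. The linear terms cancel, because $R-1/c=c^2/2$. At $s=m_j$ we obtain

$$S_j-S_c=\frac c2\Big(M(v^2)-\lambda(Mv)^2\Big)+O(\varepsilon^{3/2}).$$

Using $\lambda=\mu\cot\mu$, we compute

$$
\begin{aligned}
M(v^2)&=(\alpha^2+\tilde\alpha^2)\frac{\sin2\mu}{2\mu}+2\alpha\tilde\alpha+o(\varepsilon),\\
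\lambda(Mv)^2&=(\alpha+\tilde\alpha)^2\,\frac{\sin2\mu}{2\mu}+o(\varepsilon).
\end{aligned}
$$

Therefore

$$S_j-S_c=\kappa\alpha\tilde\alpha+o(\varepsilon)=\varepsilon\big(e^{-\mu(\ell_j-\ell_j^*)}+o(1)\big).$$

For small $\varepsilon$, the continuous function $S_j-S_c-\varepsilon$ is positive on the face $\ell_j=\ell_j^*-1$ of the cube and negative on the opposite face. By the Poincaré–Miranda theorem, a form of Brouwer's theorem [6], there is a point of the cube at which $S_j=S_c+\varepsilon$ for every $j$.

At this point, (14) and (16) give

$$0=S_j-S_{j-1}=\beta_j\int\chi_j\,\frac{\sin\theta}{q}\,ds.$$

On the support of $\chi_j$, the function $f$ is $O(\varepsilon)$-close to $f^{(a_j)}(\cdot-s_j)$. So the integral is positive. Hence every $\beta_j$ vanishes, and $f$ is an exact periodic solution of (4) with $S_f=S_c+\varepsilon$.

### Step 5: arbitrary sequences

For a general sequence $(a_j)$, apply Steps 3 and 4 to periodic sequences that agree with it for $|j|\le k$. All bounds are independent of the period.

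Let $k\to\infty$ along a subsequence on which every gap converges and the solutions converge locally in $C^1$. The limit solves (4) and has $S_f=S_c+\varepsilon$. It has the form

$$f=f^0+h,\qquad \|h\|_X\le C\varepsilon,\qquad |\ell_j-\ell_j^*|\le1.$$

### Step 6: the shape of the wave

At every point, $f$ is within $O(\sqrt\varepsilon)$ of the solitary wave with the nearest centre. Thus $\sup|\theta|<\pi/2$. By Section 2, $f$ gives a smooth solution of (1), and $\Psi_y=\operatorname{Re}e^f$ is bounded below by a positive constant.

By (8), we can fix $r_0,\delta>0$ such that each of the three solitary waves satisfies
$$\theta'(s)\le-\delta e^{-\mu|s|}\qquad\text{for }|s|\ge r_0.$$

On $[s_j-r_0,\,s_j+r_0]$ we have $f=f^{(a_j)}(\cdot-s_j)+O(\varepsilon)$ in $C^1$. By Lemma 5, $\theta$ has exactly one zero in this interval. It lies at $s_j+O(\varepsilon)$, and $\theta$ changes there from negative to positive. By (5) this point is a local maximum of the surface, and its height is $H_{a_j}+O(\varepsilon)$.

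On $[s_j+r_0,\,s_{j+1}-r_0]$, every $v_k$ contributes negatively to $\theta'$. The nearest one contributes at most $-\delta'\sqrt\varepsilon$ for a fixed $\delta'>0$, while $h$ contributes $O(\varepsilon)$. So $\theta'<0$ on this interval. The surface has exactly one critical point there, and it is a minimum.

This proves parts 1 and 2 of Theorem 1. If $(a_j)$ has period $n$, then $f$ has period $s_n$. Hence $z(\zeta+s_n)-z(\zeta)$ is a real constant, and translation by this constant maps the wave to itself and $x_j$ to $x_{j+n}$. This proves part 3. ∎

## References

1. C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, *Arch. Rational Mech. Anal.* 76 (1981), 9–95.
2. B. Buffoni, E. N. Dancer and J. F. Toland, The sub-harmonic bifurcation of Stokes waves, *Arch. Ration. Mech. Anal.* 152 (2000), 241–271.
3. B. Buffoni, M. D. Groves and J. F. Toland, A plethora of solitary gravity-capillary water waves with nearly critical Bond and Froude numbers, *Phil. Trans. R. Soc. Lond. A* 354 (1996), 575–607.
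4. W. Craig and P. Sternberg, Symmetry of solitary waves, *Comm. Partial Differential Equations* 13 (1988), 603–633.
5. M. G. Crandall and P. H. Rabinowitz, Bifurcation, perturbation of simple eigenvalues and linearized stability, *Arch. Rational Mech. Anal.* 52 (1973), 161–180.
6. A. Granas and J. Dugundji, *Fixed Point Theory*, Springer, 2003.
7. A. J. Homburg and J. Knobloch, Multiple homoclinic orbits in conservative and reversible systems, *Trans. Amer. Math. Soc.* 358 (2006), 1715–1740.
8. V. Kozlov, On non-uniqueness of solitary waves on two-dimensional rotational flow, arXiv:2404.00664.
9. V. Kozlov and E. Lokharu, Small-amplitude steady water waves with critical layers: non-symmetric waves, *J. Differential Equations* 267 (2019), 4170–4191.
10. V. Kozlov, E. Lokharu and M. H. Wheeler, Nonexistence of subcritical solitary waves, *Arch. Ration. Mech. Anal.* 241 (2021), 535–552.
11. M. S. Longuet-Higgins and M. J. H. Fox, Asymptotic theory for the almost-highest solitary wave, *J. Fluid Mech.* 317 (1996), 1–19.
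12. O. Mæhlen and D. Svensson Seth, Asymmetric travelling wave solutions of the capillary-gravity Whitham equation, arXiv:2312.15343.
13. P. I. Plotnikov, Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals, *Math. USSR-Izv.* 38 (1992), 333–357.
14. D. Svensson Seth, On small-amplitude asymmetric water waves, arXiv:2405.01315.
15. D. V. Turaev and L. P. Shil'nikov, On Hamiltonian systems with homoclinic curves of a saddle, *Soviet Math. Dokl.* 39 (1989), 165–168.
16. Y. Wang, S. Yan and M. Zhou, Asymmetric periodic water waves in finite depth, arXiv:2609.08150.
17. J. A. Zufiria, Weakly nonlinear non-symmetric gravity waves on water of finite depth, *J. Fluid Mech.* 180 (1987), 371–385; Non-symmetric gravity waves on water of infinite depth, *J. Fluid Mech.* 181 (1987), 17–39.
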